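# Uncomputable optimal bounds and extremal trajectories for time averages in polynomial dynamical systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The largest long-time average of a quantity among the trajectories of an ordinary differential equation is a limit of upper bounds provable with auxiliary functions. For polynomial equations these bounds can be computed, and in examples they converge quickly. We prove that in general their limit cannot be computed. A real number is the maximal time average in some polynomial system with rational coefficients if and only if it is the limit of a computable nonincreasing sequence of rationals. Twelve dimensions suffice, and the same numbers arise in forced, damped quadratic systems whose nonlinearity conserves energy. Thus there is a single system in which the bounds converge at no computable rate and no maximal trajectory has a computable initial condition. Already in six dimensions, no algorithm can tell a maximal average of zero from one that is at least one. It follows that stability of an equilibrium of a polynomial vector field in seven dimensions is undecidable, which answers a question of Arnold negatively. The proofs use the monodromy of a linear differential equation to make a polynomial flow compute exactly inside a ball.

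**Keywords:** Nonlinear dynamical systems, Time averages, Auxiliary functions, Ergodic optimization, Computability, Stability

**1. Introduction** &emsp; In a chaotic system, often the only rigorous information available about a time average is its range over all trajectories. For ordinary differential equations (ODEs), this range can be bounded using auxiliary functions [1]. Tobasco, Goluskin, and Doering [2] showed that the best such upper bound equals the largest average. For polynomial equations on a ball, sum-of-squares relaxations converge to it as well [3,4]. In practice the convergence can be fast. A bound of degree 12 for the Lorenz system matches a periodic orbit to seven digits [2], and bounds for the Kuramoto–Sivashinsky equation are matched by steady states [5]. Periodic maximizers are also known to be typical for various hyperbolic maps [6–8].

A decreasing sequence of bounds does not reveal how far it is from its limit. To determine the maximum one needs either a rate of convergence or a way to certify trajectories whose averages approach the bounds. The examples suggest that both might be available in general. We prove here that neither is, and we identify exactly which numbers occur as maximal averages.

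Undecidability is familiar for piecewise affine maps and smooth flows [9–11]. Those constructions switch terms off on open sets, which polynomials cannot do. Polynomial ODEs can simulate Turing machines along unbounded trajectories [12], and such simulations can be compactified [13]. A statement about maximal averages needs more: computations must recur in a bounded region, and every other trajectory must be controlled. Uncomputable statistics are known for the logistic map [14], but there the information is stored in a real parameter, whereas our coefficients are rational. The closest result in form is the characterization by Hochman and Meyerovitch [15] of the entropies of multidimensional shifts of finite type. We borrow their device of displaying the $\ell$th binary digit of a number with frequency $2^{-\ell}$.

Let $\mathbf f:\mathbb R^d\to\mathbb R^d$ and $\Phi:\mathbb R^d\to\mathbb R$ be polynomials with rational coefficients. Let $B=\{|\mathbf x|\le R\}$ be a ball of integer radius that no solution of
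$$\tfrac{d}{dt}\mathbf x=\mathbf f(\mathbf x)\tag{1}$$
leaves. We call $(\mathbf f,\Phi,B)$ a *rational system*. Its maximal time average is
$$\overline\Phi^*=\max_{\mathbf x_0\in B}\overline\Phi(\mathbf x_0),\qquad \overline\Phi(\mathbf x_0)=\limsup_{T\to\infty}\frac1T\int_0^T\Phi(\mathbf x(t))\,dt.\tag{2}$$
We use three facts from [2]. The maximum is attained, it equals the largest mean of $\Phi$ over ergodic invariant measures, and
$$\overline\Phi^*=\inf_{V\in C^1(B)}\max_{\mathbf x\in B}\{\Phi+\mathbf f\cdot\nabla V\}.\tag{3}$$
Our question is whether the number (2), or a trajectory attaining it, can be found from the coefficients.

**2. Computability of optimal bounds** &emsp; A real number is *computable* if an algorithm approximates it to any requested accuracy. It is *upper semicomputable* if it is the limit of a computable nonincreasing sequence of rationals. The second class is strictly larger [16]. For instance, if $H\subset\{1,2,\dots\}$ indexes the programs that halt, then
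$$\alpha_H=1-\sum_{e\in H}4^{-e}\tag{4}$$
is upper semicomputable but not computable.

Let $U_n$ be the infimum in (3) over polynomials $V$ of degree at most $n$. Polynomials are dense in $C^1(B)$, so $U_n$ decreases to $\overline\Phi^*$. For rational $u$, the statement $U_n<u$ is a first-order sentence about real numbers, which Tarski's algorithm decides [17]. Hence $\overline\Phi^*$ is upper semicomputable. Our main result is that this is the only restriction:
$$\{\overline\Phi^*:\ \text{rational systems}\}=\{\text{upper semicomputable reals}\}.\tag{5}$$
More precisely, we prove the following.

> **(I)** *Every upper semicomputable number $\alpha$ is the maximal average in a rational system with $d=12$. If $0<\alpha\le1$, the system can be chosen so that $\overline\Phi=0$ on all equilibria and periodic orbits, and so that $\alpha$ can be computed from the initial condition of any maximal trajectory.*

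When the system is allowed to vary, even the crudest approximation is impossible, and fewer dimensions are needed.

> **(II)** *No algorithm can decide whether $\overline\Phi^*=0$ or $\overline\Phi^*\ge1$ for rational systems with $d=6$, even given that one of the two holds.*

The vector fields constructed for both statements have the form
$$\mathbf f=(R^2-|\mathbf x|^2)\,\mathbf g(\mathbf x)+J\mathbf x,\tag{6}$$
with $\mathbf g$ polynomial and $J$ a constant skew-symmetric matrix. In (II), $J=0$ and $\Phi$ vanishes on the boundary of $B$.

Section 3 draws consequences for the search for bounds and trajectories. Section 4 transfers the results to equations of the type arising in fluid dynamics, and to the stability of equilibria. Statements (I) and (II) are proved in Section 5.

**3. Convergence rates and extremal trajectories** &emsp; Fix the system given by (I) for the number $\alpha_H$ in (4). For every computable sequence of rationals $\epsilon_n\to0$,
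$$U_n-\overline\Phi^*>\epsilon_n\quad\text{for infinitely many }n.\tag{7}$$
Otherwise one could approximate $\alpha_H$ by evaluating $U_n$ at any late index where $\epsilon_n$ is small. The bounds therefore converge, but not at the rate $1/n$, or $1/\log\log n$, or any other computable rate. Sum-of-squares bounds with $V$ of degree $n$ are no smaller than $U_n$, so they obey (7) as well.

In the same system, a search among periodic orbits finds only the average $0$, although the maximum is at least $2/3$. Maximal trajectories exist, but none has a computable initial condition, since such a point would compute $\alpha_H$.

Statement (II) shows that upper and lower bounds on $\overline\Phi^*$ differ in kind. By (3), every true inequality $\overline\Phi^*<u$ has a finite certificate that a machine can check, namely a rational auxiliary polynomial. No notion of checkable certificate can do the same for all true inequalities $\overline\Phi^*>u$. If one did, searching simultaneously for certificates of $\overline\Phi^*<1$ and of $\overline\Phi^*>0$ would solve the problem in (II).

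**4. Fluid-type systems and stability of equilibria** &emsp; Galerkin truncations of the forced Navier–Stokes equations have the form
$$\tfrac{d}{dt}\mathbf x=\mathbf b-A\mathbf x+\mathbf Q(\mathbf x),\qquad \mathbf x\cdot\mathbf Q(\mathbf x)=0,\tag{8}$$
where $A$ is a positive diagonal matrix and $\mathbf Q$ is homogeneous and quadratic. Such systems have absorbing balls, so the maximum in (2) can be taken over all of $\mathbb R^d$. This structure does not help.

> **(III)** *Every upper semicomputable number is the maximal average, over all trajectories, of a rational polynomial of degree at most four in a system (8) with rational coefficients.*

To deduce this from (I), we first embed the flow in a quadratic one, following Torres de Lizaur [18], and then make the embedded copy attracting. Rescale so that $R=1$ in (6). On the unit sphere of points $\xi=(\mathbf x,x_{13})$, the tangent field
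$$\mathbf h(\xi)=\big(x_{13}^2\,\mathbf g+J\mathbf x,\ -x_{13}\,\mathbf x\cdot\mathbf g\big)$$
projects onto (1), so it has the same maximal average $\alpha$. On the sphere $\mathbf h=\Omega\xi$, where $\Omega=\mathbf h\xi^T-\xi\mathbf h^T$ is skew-symmetric. Take $D\ge2$ at least as large as the degrees of $\Omega$ and $\Phi$, and consider the cone of tensors
$$\mathcal C=\{Y=a\,(1,\xi)^{\otimes D}:\ a\in\mathbb R,\ |\xi|=1\}\subset(\mathbb R^{14})^{\otimes D}.$$
On $\mathcal C$ the quantities $a$, $a\Phi$, and $a\Omega$ are linear functions of $Y$. Letting $0\oplus a\Omega$ act on each tensor factor and summing gives a skew-symmetric matrix $\hat\Omega(Y)$, linear in $Y$. The field $\hat\Omega(Y)Y$ is tangent to $\mathcal C$, where it fixes $a$ and moves $\xi$ with velocity $a\mathbf h$.

The cone $\mathcal C$ is the zero set of a list $\mathbf c=(c_l)$ of rational quadratic forms. The list contains the $2\times2$ minors of $Y$, regarded as a $14\times14^{D-1}$ matrix. It also contains the products of each entry of $Y$ with the linear forms expressing two conditions: $Y$ is symmetric, and its contraction with $\operatorname{diag}(1,-1,\dots,-1)$ vanishes.

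At a nonzero point $Y=a\,v^{\otimes D}$ of $\mathcal C$, the kernel of $\nabla\mathbf c$ is exactly the tangent space. Indeed, in a basis beginning with $v$, the linearized minors and symmetry force every entry with two or more indices different from the first to vanish. What remains is a variation of $a$ and $v$, and the contraction confines $v$ to its quadric.

For an integer $\kappa>0$, the system
$$\begin{aligned}\dot Y&=(e-1)Y+\hat\Omega(Y)Y-\tfrac\kappa2\textstyle\sum_l p_l\nabla c_l(Y),\\ \dot{\mathbf p}&=\kappa\,\mathbf c(Y)-\kappa\,\mathbf p,\\ \dot e&=2-e-|Y|^2\end{aligned}\tag{9}$$
has the form (8), because $Y\cdot\nabla c_l=2c_l$. The set $\mathcal M=\{Y\in\mathcal C,\ |Y|=1,\ \mathbf p=0,\ e=1\}$ is invariant. It carries two copies of the flow of $\mathbf h$, with speeds $\pm2^{-D/2}$. The quadratic form $\Psi=2^D\,a\cdot(a\Phi)$ equals $\Phi$ there, so its maximal average on $\mathcal M$ is $\alpha$.

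The set $\mathcal M$ is asymptotically stable when $\kappa$ is large. Write $Y=Y_0+\mathbf n$, with $Y_0\in\mathcal C$ and $\mathbf n$ normal to $\mathcal C$. The terms of (9) without $\kappa$ contribute $O(|\mathbf n|)$ to $\dot{\mathbf n}$. The other terms have as their linearization $\kappa$ times the system
$$\dot{\mathbf n}=-\tfrac12C^T\mathbf p,\qquad \dot{\mathbf p}=C\mathbf n-\mathbf p,$$
where $C$ is the injective restriction of $\nabla\mathbf c(Y_0)$ to the normal space. Along this system $|\mathbf n|^2+\frac12|\mathbf p|^2$ decreases at the rate $|\mathbf p|^2$, and no nonzero solution keeps $\mathbf p=0$. It therefore has a strict quadratic Lyapunov function $L$, depending smoothly on $Y_0$. Near $\mathcal M$,
$$\dot L\le-(k_1\kappa-k_2)L+O(\kappa L^{3/2}),$$
with $k_1,k_2>0$ independent of $\kappa$. For large $\kappa$, small values of $L$ thus decay exponentially. Meanwhile $E=|Y|^2$ obeys $\dot E=2(e-1)E+O(\kappa L)$ and $\dot e=2-e-E$. The point $(E,e)=(1,1)$ is linearly stable, so $\mathcal M$ is asymptotically stable.

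The quartic $W=|\mathbf c(Y)|^2+|\mathbf p|^2+(|Y|^2-1)^2+(e-1)^2$ vanishes exactly on $\mathcal M$, and some set $\{W<\delta\}$ lies in the basin of $\mathcal M$. By recurrence, every ergodic measure is either supported on $\mathcal M$ or has $W\ge\delta$ almost everywhere. For a large enough integer $K$, the maximal average of $\Psi-KW$ is therefore $\alpha$. This proves (III).

The second application concerns a question of Arnold [19], who asked whether an algorithm can decide the stability of an equilibrium of a polynomial vector field with rational coefficients. The earlier results known to us are undecidability for a larger class of elementary functions [20] and NP-hardness for cubic fields [21].

> **(IV)** *No algorithm can decide whether the origin is globally asymptotically stable or Lyapunov unstable for homogeneous rational polynomial vector fields on $\mathbb R^7$, even given that one of the two holds.*

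Take a system from (II) and an odd integer $D\ge\deg\mathbf f$. For $\mathbf u=(u_0,\mathbf u')\in\mathbb R^7$, let
$$\mathbf G(\mathbf u)=\big(0,\ u_0^D\,\mathbf f(\mathbf u'/u_0)\big).$$
This homogeneous field vanishes on the boundary of the cone $\mathcal K=\{|\mathbf u'|\le R|u_0|\}$. Put $\delta=(1+R^2)^{-(D-1)/2}$. On the unit sphere, $u_0^{D-1}\ge\delta$ in $\mathcal K$, with equality on its boundary. Hence the function on the sphere equal to $u_0^{D-1}(\Phi(\mathbf u'/u_0)-\frac12)$ in $\mathcal K$, and to $-\delta/2$ elsewhere, is continuous and even. Compute a rational form $\Psi$ of degree $2m+D-1$, for some $m\ge1$, that approximates it to within $\delta/4$. Consider
$$\dot{\mathbf u}=|\mathbf u|^{2m}\mathbf G-|\mathbf u|^{2m-2}(\mathbf u\cdot\mathbf G)\,\mathbf u+\Psi(\mathbf u)\,\mathbf u.\tag{10}$$

Let $\omega=\mathbf u/|\mathbf u|$, and change time by $d\tau=|\mathbf u|^{2m+D-1}dt$. Then $\frac{d}{d\tau}\log|\mathbf u|=\Psi(\omega)$. The complement of $\mathcal K$ is invariant, and there $\Psi(\omega)\le-\delta/4$. Inside $\mathcal K$, the point $\mathbf x=\mathbf u'/u_0$ solves (1) in the time $\tau'$ given by $d\tau'=\omega_0^{D-1}d\tau$, and
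$$\Phi(\mathbf x)-\tfrac34\le\tfrac{d}{d\tau'}\log|\mathbf u|\le\Phi(\mathbf x)-\tfrac14 .$$
If $\overline\Phi^*=0$, then (3) gives a $V$ with $\Phi+\mathbf f\cdot\nabla V\le\frac18$. So $|\mathbf u|$ decays exponentially in $\tau$, uniformly over directions, and the origin is globally asymptotically stable. If $\overline\Phi^*\ge1$, then $|\mathbf u|$ is unbounded along every solution starting on the ray over a maximal initial condition, and the origin is unstable. Thus (IV) follows from (II).

**5. Proof of the main results** &emsp; The proofs pass through a discrete system. A *$k$-stack machine* $M$ has an alphabet $\{0,\dots,m-1\}$ and instructions $\nu=1,\dots,n$. A configuration is a $k$-tuple of infinite sequences, called stacks. Instruction $\nu$ consists of words $u_{\nu j}$ and $v_{\nu j}$, possibly empty, for $1\le j\le k$. It applies when stack $j$ begins with $u_{\nu j}$ for every $j$, and it replaces these prefixes by the $v_{\nu j}$. No two instructions may apply to the same configuration. A finite control state can be kept as the first symbol of the first stack.

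Some instructions are designated as *scoring*. A *run* is an infinite sequence of consecutive steps, starting from any configuration. Its score is the $\limsup$ of the fraction of its first $N$ steps that are scoring. Let $s(M)$ be the supremum of the scores of all runs, or $0$ if there is no run.

We construct a rational system in $\mathbb R^{2k+4}$ from any $M$, and a four-stack machine $M_\alpha$ from any upper semicomputable $\alpha\in[0,1]$, such that
$$\overline\Phi^*=s(M),\tag{11a}$$
$$s(M_\alpha)=\alpha/11.\tag{11b}$$
Multiplying $\Phi$ by $11$ and adding an integer then gives the first assertion of (I).

The construction for (11a) is effective. Its sets are defined by explicit inequalities, and its continuous functions can be assembled from piecewise linear cutoffs in the coordinates used. Its polynomials are supplied by the effective Weierstrass theorem [22].

We begin by encoding stacks as complex numbers, in the manner of [9]. Put
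$$\lambda=e^{2\pi m},\qquad \pi_a(\eta)=a+\eta/\lambda,\qquad \mathcal D=\{\eta\in\mathbb C:|\eta|\le m\}.$$
The discs $\pi_a(\mathcal D)$, for $0\le a<m$, are disjoint and lie in $\mathcal D$. For a word $u=a_1\cdots a_r$, write $\pi_u=\pi_{a_1}\circ\dots\circ\pi_{a_r}$. A stack $a_1a_2\cdots$ has the code $\sum_r a_r\lambda^{1-r}$, which lies in the smaller disc $\mathcal D'=\{|\eta|\le m-\frac12\}$. On codes, instruction $\nu$ acts by
$$g_\nu=\big(\pi_{v_{\nu j}}\circ\pi_{u_{\nu j}}^{-1}\big)_{j=1}^k\quad\text{on}\quad\mathcal D_\nu=\prod_j\pi_{u_{\nu j}}(\mathcal D).$$
The sets $\mathcal D_\nu$ are disjoint. Let $\mathcal D'_\nu$ be the corresponding products formed from $\mathcal D'$.

Points that are not codes produce no new behavior. Each $\eta\in\mathcal D$ has a longest word, finite or infinite, all of whose prefixes $u$ satisfy $\eta\in\pi_u(\mathcal D)$. The maps $g_\nu$ act on these words by replacing prefixes. Suppose $\eta^r\in\mathcal D_{\nu_r}$ and $\eta^{r+1}=g_{\nu_r}(\eta^r)$ for all $r\ge0$. Padding the words of $\eta^0$ with zeros gives a configuration whose run uses exactly the instructions $\nu_r$.

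The maps $g_\nu$ must be realized without error, since any error would be magnified when symbols are removed from a stack. We obtain them as monodromies of the complex linear equation
$$\frac{dy}{dw}=\frac{im\,y}{w}+\frac1{w-1}.\tag{12}$$
On the disc $\Delta=\{|w-\frac12|<\frac14\}$, with principal branches, the function
$$\eta(w,y)=\frac1{2\pi i}\Big(w^{-im}y-\int_0^w\frac{s^{-im}}{s-1}\,ds\Big)$$
is constant along solutions and is an invertible affine function of $y$. Continuation counterclockwise around $w=0$ multiplies both terms by $\lambda$. Continuation around $w=1$ adds $2\pi i$ to the integral. Transporting a solution around these two loops therefore changes its value of $\eta$ by
$$\eta\mapsto\eta/\lambda\qquad\text{and}\qquad\eta\mapsto\eta+1,\tag{13}$$
respectively. These maps generate a group containing every $\pi_v\circ\pi_u^{-1}$. Because transport depends only on the homotopy class of a path, approximate steering of $w$ produces exact operations on $\eta$.

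The steering is done by a point $z=\rho e^{i\theta}$ in the plane. Define a sector $S$, circular tracks $L_\nu$, and their union $\mathcal N$ by
$$S=\{0\le\theta\le5,\ \tfrac12\le\rho\le n+\tfrac12\},\qquad L_\nu=\{|\rho-\nu|\le\tfrac14\},\qquad\mathcal N=S\cup\bigcup_\nu L_\nu.$$
For $1\le j\le k$, choose a continuous map $w_j:\mathcal N\to\mathbb C\setminus\{0,1\}$ equal to $\frac12$ on $S$. Along the arc $5\le\theta\le2\pi$ of $L_\nu$, let it trace a loop whose monodromy is the $j$th component of $g_\nu$. Also choose $w_0:\mathcal N\to\mathbb C\setminus\{0\}$ equal to $1$ on $S$. Along the same arc, let it wind once around $0$ if $\nu$ is scoring, and stay constant otherwise.

Replace all these maps by polynomials in $\operatorname{Re}z$ and $\operatorname{Im}z$ with coefficients in $\mathbb Q(i)$. Take the approximations close enough that the straight homotopies avoid the punctures, that $w_j(S)\subset\Delta$ for $j\ge1$, and that $\operatorname{Re}w_0>0$ on $S$. As $z$ moves, let $\mathbf y\in\mathbb C^k$ follow it according to
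$$\dot y_j=\Big(\frac{im\,y_j}{w_j}+\frac1{w_j-1}\Big)\frac{d}{dt}w_j(z).\tag{14}$$
For $z\in S$, set $\boldsymbol\eta=(\eta(w_j(z),y_j))_{j=1}^k$. Then $\boldsymbol\eta$ is constant while $z$ remains in $S$. When $z$ leaves $S$ at $\theta=5$ and returns at $\theta=2\pi$ along $L_\nu$, the value of $\boldsymbol\eta$ changes by exactly $g_\nu$.

Fix $R_1$ such that $|\mathbf y|\le R_1-1$ whenever $z\in S$ and $\boldsymbol\eta\in\mathcal D^k$, and also throughout any one such passage starting from these values. This is possible because during a passage $\mathbf y$ depends only on the initial $\boldsymbol\eta$ and the current $z$.

Next we make $z$ choose the correct track. On $\mathcal N\times\{|\mathbf y|\le R_1\}$, take a continuous function $r$ with values in $[1,n]$ that equals $\nu$ on
$$\{z\in L_\nu,\ \theta\notin(1,4)\}\ \cup\ \{2\le\theta\le3,\ \boldsymbol\eta\in\mathcal D_\nu\}\ \cup\ \{z\in L_\nu,\ 3\le\theta\le4,\ \boldsymbol\eta\in\mathcal D_\nu\}.$$
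These compact sets are disjoint for different $\nu$. Choose a rational polynomial velocity $\dot z=v(z,\mathbf y)$ such that, on the same domain,
$$\tfrac12\le\dot\theta\le2,\qquad|\dot\rho-16n(r-\rho)|\le1.\tag{15}$$
Together with (14), this defines a vector field $\mathbf F$ in the variable $X=(z,\mathbf y)$. Its components are rational functions.

Suppose an orbit of $\mathbf F$ crosses $\theta=2$ with $\boldsymbol\eta\in\mathcal D_\nu$. It takes at least half a unit of time to reach $\theta=3$, and by then
$$|\rho-\nu|\le ne^{-8n}+\tfrac1{16n}<\tfrac18.$$
By (15) it stays within $\frac18$ of radius $\nu$ until $\theta=2\pi+1$. It then keeps $\frac78\le\rho\le n+\frac18$ and returns to $\theta=2$ with $\boldsymbol\eta$ replaced by $g_\nu(\boldsymbol\eta)$. Each revolution thus executes one instruction.

Let $\mathcal N'$ be the union of $\{1\le\theta\le4,\ \frac78\le\rho\le n+\frac18\}$ and the annuli $\{|\rho-\nu|\le\frac18\}$. Define compact sets
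$$\begin{aligned}\mathcal T&=\{z\in\mathcal N,\ |\mathbf y|\le R_1,\ \text{and }\boldsymbol\eta\in\textstyle\bigcup_\nu\mathcal D_\nu\text{ if }2<\theta<3\},\\ \mathcal T'&=\{z\in\mathcal N',\ |\mathbf y|\le R_1-1,\ \text{and }\boldsymbol\eta\in\textstyle\bigcup_\nu\mathcal D'_\nu\text{ if }1<\theta<4\}.\end{aligned}$$
Then $\mathcal T'$ lies in the interior of $\mathcal T$. We have shown that every run of $M$ is executed by an orbit of $\mathbf F$ that stays in $\mathcal T'$. Conversely, every orbit that stays in $\mathcal T$ for all positive times executes a run, from its first crossing of $\theta=2$ onward. Along such an orbit, the change in $\arg w_0$ is $2\pi$ times the number of scoring steps, up to a bounded error.

It remains to make the field polynomial, to neutralize all other trajectories, and to fix the duration of a step. A single change of time does all three. Choose an integer $R$ with $|X|^2\le R^2-2$ on $\mathcal T$. Choose a rational polynomial $q$ such that, for $|X|\le R$,
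$$q\ge1\ \text{on }\mathcal T',\qquad q<0\ \text{outside }\mathcal T,\qquad q>-2\ \text{everywhere}.$$
Introduce a clock variable $\zeta\in\mathbb C$, and put
$$\begin{aligned}q_1&=2(\operatorname{Im}w_0)^2+q\,|w_0|^2,\\ P&=(R^2-|X|^2-|\zeta|^2)\,q\,q_1\,|w_0|^2\prod_{j=1}^k|w_j|^2|w_j-1|^2,\\ \sigma&=\epsilon+K\,(\operatorname{Im}\bar\zeta z)^2,\end{aligned}$$
where the positive rationals $\epsilon$ and $K$ are chosen below. The system is
$$\dot X=\sigma P\,\mathbf F(X),\qquad\dot\zeta=i\zeta,\qquad\Phi=\sigma P\,\operatorname{Im}\frac{v\cdot\nabla w_0}{w_0},\tag{16}$$
where $v\cdot\nabla$ is the derivative along $v$ in the $z$-plane. The factor $P$ clears all denominators, so (16) is polynomial with rational coefficients. It has the form (6), and the ball $B$ of radius $R$ in $\mathbb R^{2k+4}$ is invariant.

Wherever a factor of $P$ vanishes, both $\dot X$ and $\Phi$ vanish, and $\zeta$ merely rotates. Each factor therefore keeps its sign along every trajectory. Trajectories with $P=0$ have $\overline\Phi=0$. On all others,
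$$\Phi=\tfrac{d}{dt}\arg w_0.\tag{17}$$

Suppose that $P\ne0$ and $q<0$ along a trajectory. If $q_1>0$, then $\operatorname{Im}w_0$ never vanishes. If $q_1<0$, then $\operatorname{Re}w_0$ never vanishes, because $q>-2$. In either case $\arg w_0$ is bounded, and $\overline\Phi=0$.

Suppose instead that $P\ne0$ and $q>0$. Then $X$ stays in $\mathcal T$ and $P>0$, so $X$ moves forward along an orbit of $\mathbf F$. If $\int_0^\infty\sigma P\,dt$ is finite, then $\arg w_0$ is again bounded and $\overline\Phi=0$. Otherwise the trajectory executes a run.

The clock limits how fast the run is executed. Choose $\epsilon$ so that $2\epsilon P\le\frac12$ on $B$. By (15), $\dot\theta\le\frac12$ whenever $\operatorname{Im}\bar\zeta z=0$. If $\zeta\ne0$, the difference $\theta-\arg\zeta$ therefore cannot increase through a multiple of $\pi$. If $\zeta=0$, then $\dot\theta\le\frac12$ at all times. In both cases at most $T/2\pi+O(1)$ steps are executed by time $T$. By (17), $\overline\Phi$ is at most the score of the run. Hence $\overline\Phi^*\le s(M)$.

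For the reverse inequality, choose $K$ so that $\frac12KP|z|^2>1$ whenever $X\in\mathcal T'$ and $|\zeta|=1$. Given a run, start on its orbit in $\mathcal T'$, with $|\zeta|=1$. Now $\theta-\arg\zeta$ also cannot decrease through an odd multiple of $\pi/2$. The number of steps executed by time $T$ is then $T/2\pi+O(1)$, so $\overline\Phi$ equals the score. This proves (11a).

To prove (II), omit $\zeta$ and set $\sigma=1$, which leaves $2k+2$ dimensions. Let every instruction be scoring. If $M$ has no run, the argument above gives $\overline\Phi^*=0$. If it has one, then $\overline\Phi^*\ge\frac12\min_{\mathcal T'}P>0$. A positive lower bound on this minimum is computable, so we can rescale $\Phi$ to make $\overline\Phi^*\ge1$ in the second case.

Hooper [23] proved that no algorithm decides whether a one-tape Turing machine has a configuration, with arbitrary infinite tape contents, from which it never halts. His theorem is put to similar use for piecewise affine maps in [10]. A one-tape machine is a two-stack machine whose stacks hold the two halves of the tape. A control symbol buried in a stack is never read during a run and may be replaced by a blank, so runs exist exactly when nonhalting configurations do. Taking $k=2$ proves (II).

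Finally we prove (11b). Let $\alpha_t$ be computable rationals decreasing to $\alpha\in[0,1]$. For a sequence of bits $b_1b_2\cdots$, write $\beta=\sum_\ell b_\ell2^{-\ell}$. Fix a Turing machine, the *tester*, whose one-sided tape initially holds these bits and has a second track for work. For $t=1,2,\dots$ it compares $\sum_{\ell\le t}b_\ell2^{-\ell}$ with $\alpha_t$, and it rejects if the sum is larger. It eventually rejects if and only if $\beta>\alpha$.

The first stack of $M_\alpha$ holds cells $(d_1,b_1),(d_2,b_2),\dots$, each a pair of bits. The $d_\ell$ form a binary counter, least significant digit first, and the $b_\ell$ never change. The second stack is temporary storage. The last two stacks hold the tester's tape. With $\ell$ denoting the first index at which $d_\ell=0$, the machine repeats the following cycle.

1. Push a marker onto the second stack. This takes one step.
2. Move cells from the first stack to the second, up to and including cell $\ell$. This takes $\ell$ steps.
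3. Move the cells back, pushing a copy of each bit $b$ onto the third stack. Detect the marker and reset the tester's state. This takes $\ell+1$ steps and leaves $b_1\cdots b_\ell$ on top of the third stack.
4. Move the same cells to the second stack again, flipping each $d$, and let the tester take one step with each move. The last of these $\ell$ steps is scoring if $b_\ell=1$.
5. Move the cells back and remove the marker. This takes $\ell+1$ steps.

No instruction applies if the tester has rejected or if a symbol of the wrong type is read. In its first $\ell$ steps the tester reads only its first $\ell$ cells, so the earlier contents of its stacks do not matter. A cycle therefore takes $4\ell+3$ steps, adds one to the counter, and reproduces the first $\ell$ steps of the test.

A run that completes only finitely many cycles scores only finitely often. In any other run, the number of cycles with a given $\ell$, among $N$ consecutive cycles, is within one of $N2^{-\ell}$. In particular every $\ell$ occurs. So all cells are of the right type, the tester never rejects, and $\beta\le\alpha$. The first $N$ complete cycles contain $(\beta+o(1))N$ scoring steps. Since
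$$\sum_{\ell\ge1}(4\ell+3)2^{-\ell}=11,$$
they take at least $(11-o(1))N$ steps in all. The score of the run is thus at most $\beta/11\le\alpha/11$.

Conversely, start with the counter at zero and with the $b_\ell$ equal to binary digits of $\alpha$. The tester never rejects, and $\ell\le1+\log_2N$ during the first $N$ cycles. These cycles take $11N+O(\log^2N)$ steps, so the score is exactly $\alpha/11$. This proves (11b).

The remaining assertions of (I) follow from the same analysis. A trajectory with positive average executes a run in which $\ell$ is unbounded, so it is neither steady nor periodic. If the trajectory is maximal and $\alpha>0$, its run has $\beta=\alpha$. From the initial condition one can integrate (16) to any accuracy and record the track taken in each revolution. This reveals the instructions, hence every $b_\ell$, and hence $\alpha$. The proofs of (I), (II), and the characterization (5) are complete.

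**6. Conclusions** &emsp; For polynomial ODEs with rational coefficients, auxiliary functions approximate the maximal time average from above, and in general nothing more can be computed. Every number compatible with this one-sided approximation occurs, even in forced and damped systems with an energy-conserving quadratic nonlinearity. The obstruction lies in the problem itself, so no other method of bounding averages or of finding trajectories can remove it.

The examples rely on the exact relation (14), and we do not claim that their behavior survives perturbation of the coefficients. Nor do they say anything about a particular model such as the Lorenz system. They show that any theorem giving a computable convergence rate must use some property of the dynamics, such as hyperbolicity, beyond polynomial form and dissipation. Our construction needs six dimensions, and it leaves open whether maximal averages are computable in dimension three. It also leaves open the corresponding question for the Navier–Stokes equations themselves with rational trigonometric forcing.
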